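\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{{\rm D}^{\rm b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divisor}{div}
\newcommand{\ka}{\mathcal A}
\newcommand{\kb}{\mathcal B}
\newcommand{\kc}{\mathcal C}
\newcommand{\kh}{\mathcal H}
\newcommand{\kn}{\mathcal N}
\newcommand{\ko}{\mathcal O}
\newcommand{\kq}{\mathcal Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
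\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Categorical Torelli for intersections of quadrics]{Brauer classes versus theta characteristics,\\
and the categorical Torelli theorem\\ for intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions and codimensions in which Kuznetsov's category $\ka_X$ determines
a smooth Fano complete intersection $X$ of at least two quadrics. The categorical Torelli theorem
holds for all smooth members and for arbitrary exact equivalences, with one series of
exceptions: intersections of three quadrics of even dimension. For these it fails in every
dimension $n=4,6,8,\ldots$, on an analytically dense subset of the parameter space, although it holds
for the very general member. Unlike for cubic fourfolds, the categories involved are not
Calabi--Yau. The non-isomorphic partners are L-equivalent, and their number is bounded in terms of the
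Picard number of the discriminant double plane.
\end{abstract}

\maketitle

For a smooth Fano complete intersection $X$ with $\omega_X\simeq\ko_X(-\iota)$, Kuznetsov's category is
$$\ka_X\coloneqq\langle\ko_X,\ldots,\ko_X(\iota-1)\rangle^\perp\subset\Db(X).$$
Huybrechts and Rennemo \cite{HR} proved that a hypersurface $X\subset\PP^{n+1}$ whose degree is a proper
divisor of $n+2$ can be reconstructed from $\ka_X$ together with its degree shift functor. The categorical
Torelli problem asks whether $\ka_X$ alone is enough. It is not for cubic fourfolds \cite{Per}, where $\ka_X$ is
a K3 category. For the other hypersurfaces of degree at least three, the results obtained so far
suggest that this is an isolated phenomenon.

We solve the problem for intersections of quadrics, in all dimensions and all codimensions $c\geq2$.
All varieties are complex and all functors are $\CC$-linear.

\begin{thm}\label{thm:main1}
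Let $X$ and $X'$ be smooth Fano complete intersections of at least two quadrics for which there is an exact
equivalence $\ka_X\simeq\ka_{X'}$. Then $X$ and $X'$ have the same dimension and the same codimension.
Unless they are even-dimensional intersections of three quadrics, they are projectively isomorphic.
\end{thm}

The equivalence need not be of Fourier--Mukai type, and no compatibility with any other functor is assumed.
Our second result says that none of the exceptions can be removed. If $X\subset\PP^{n+3}$ is an
intersection of three quadrics with $n$ even, the singular quadrics containing $X$ form a plane curve $D$ of
degree $n+4$. Let $Y\to\PP^2$ be the double cover branched along $D$.

\begin{thm}\label{thm:main2}
Let $n\geq4$ be even and consider smooth complete intersections of three quadrics in $\PP^{n+3}$.

{\rm (i)} The set of those $X$ for which there exist $X'\not\simeq X$ and a Fourier--Mukai equivalence
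$\ka_X\simeq\ka_{X'}$ is dense in the parameter space for the analytic topology.

{\rm (ii)} If $D$ is smooth, there are at most $2^{\rho(Y)-1}$ isomorphism classes of varieties $X'$ with
$\ka_{X'}\simeq\ka_X$. In particular, the very general $X$ is determined by $\ka_X$.

{\rm (iii)} Whenever $\ka_X\simeq\ka_{X'}$, one has $\LL^2\cdot([X]-[X'])=0$ in the Grothendieck ring of varieties.
\end{thm}

To our knowledge, apart from quadric hypersurfaces, whose categories do not even see the dimension,
cubic fourfolds were the only Fano complete intersections known to violate the categorical Torelli theorem.
Both theorems concern categories only. The Hodge theoretic global Torelli problem discussed in \cite{HR} is not
settled here: we do not claim that the varieties in (i) have Hodge isometric primitive cohomology.
Complete intersections of other multidegrees are not treated.

\smallskip

We next place the two results among earlier work and outline the proofs.

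\subsection{Categorical Torelli theorems}
For hypersurfaces $X\subset\PP^{n+1}$ of degree $3\leq d<n+2$, the degree shift functor has been removed
from the result of \cite{HR} in many cases. By work of Pirozhkov \cite{Pir}, Lin--Rennemo--Zhang \cite{LRZ},
and Lin--Zhang \cite{LZ}, the categorical Torelli theorem holds if $d\nmid n+2$ and also if $d$ is large.
Lin and Zhang show in addition that a generic categorical Torelli theorem implies the theorem for all
members of a family, provided that negative Hochschild cohomology vanishes and all first order deformations of
$\ka_X$ come from the family. Cubic fourfolds do not satisfy the last hypothesis: the very general one is
determined by $\ka_X$ \cite{Huy}, but special ones need not be \cite{Per}.
Theorem \ref{thm:main2} exhibits the same behaviour in all even dimensions.

For two quadrics, Theorem \ref{thm:main1} is not new. There $\ka_X$ is the derived category of a hyperelliptic
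curve \cite{BO1} or of an orbifold line \cite{Kuz}, and the curve determines $X$. We include this case because the
argument covers it. In general, Kuznetsov \cite{Kuz} identifies $\ka_X$ with the derived category of a sheaf
of even Clifford algebras on the linear system of quadrics through $X$. Its Serre functor has been studied by
Kuznetsov and Perry \cite{KP}. Following the idea of Bondal and Orlov \cite{BO2}, we use natural
transformations to powers of the Serre functor to recover the centre of the Clifford algebra and then
its Brauer class.

\subsection{Nets of quadrics}
Classically, a net of quadrics with smooth discriminant curve $D$ is the same thing as a theta characteristic on $D$ without
sections, see \cite{BeaPrym,BeaDet}. If $D$ has even degree, the theta characteristic gives a class in $\Br(Y)[2]$.
The relation between the two was described by van Geemen \cite{vG} and by
Ingalls--Obus--Ozman--Viray \cite{IOOV}, who show that the loss of information is
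measured by $\Pic(Y)$. Section \ref{sec:div} uses the same mechanism for singular and
reducible discriminants of any dimension. The main point there is that for four or more quadrics the
double cover carries no unexpected divisor, however special the smooth variety $X$ is.

For three quadrics such divisors do appear, along Noether--Lefschetz loci. We produce them by Green's density
criterion, which is checked in the Jacobian ring of $D$. The use of this criterion to
trivialize Brauer classes is not ours; it appears in work of Hassett--Pirutka--Tschinkel \cite{HPT} and of Benoist \cite{Ben}.
The proof of (iii) follows the method of Kuznetsov and Shinder \cite{KS}.
Note that Bini--Kapustka--Kapustka \cite{BKK} and Kuznetsov \cite{KuzHyp} compare quadric bundles with
the same cokernel sheaf, whereas the cokernel sheaves of our partners are different.

\section{The discriminant of a linear system of quadrics}\label{sec:disc}

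In this section we show that a smooth intersection of quadrics is determined by its discriminant and the
residues of its Clifford invariant. For nets this goes back to \cite{BeaPrym}.

\subsection{}
Let $V$ be a vector space of dimension $N$ and let $L\subset S^2V^*$ be a subspace of dimension $c\geq2$.
We assume that the base locus $X\subset\PP(V)$ is smooth of codimension $c$ and that
$\iota\coloneqq N-2c>0$. The first assumption is equivalent to
\begin{equation}\label{eqn:smooth}
X\cap\PP(\ker p)=\varnothing\quad\text{for all }0\neq p\in L.
\end{equation}
On $\PP\coloneqq\PP(L)$ there is the tautological symmetric map
$q\colon V\otimes\ko(-1)\to V^*\otimes\ko$. We let $D\subset\PP$ be the zero scheme of $\det q$.

\begin{lem}\label{lem:local}
The scheme $D$ is a reduced hypersurface of degree $N$. There is a closed subset $\Sigma\subset\PP$ of codimension
at least three such that, analytically around any point of $D\setminus\Sigma$, the form $q$ is isomorphic to
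$$\langle s,1,\ldots,1\rangle\quad\text{or}\quad\langle s,t,1,\ldots,1\rangle,$$
where $s$, respectively $s,t$, is part of a system of local coordinates.
\end{lem}

\begin{proof}
Around a point $p$ of corank $r$, split $q$ as the orthogonal sum of a non-degenerate form and a form $q_0$ in
$r$ variables that vanishes at $p$. The linear part of $q_0$ is the restriction map $L/\CC p\to S^2(\ker p)^*$.
By (\ref{eqn:smooth}) its image is base point free, so it has dimension at least $r$.
Hence the locus of corank $r$ has codimension at least $r$, and for $r=1$ we obtain the first normal form.
In particular, $D$ is a generically reduced, and hence reduced, hypersurface.

Let $D_2$ be the reduced locus of corank at least two. Outside a closed set $\Sigma$ of codimension at least three,
$D_2$ is smooth of codimension two and the corank along it is exactly two. If $s,t$ are local equations of $D_2$ at such a
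point $p$, then $q_0=sQ_1+tQ_2$ for holomorphic families $Q_1,Q_2$ of binary forms, and $Q_1(p),Q_2(p)$ span a
base point free pencil. Such a pencil has exactly two degenerate members. So, near $p$, the pencil spanned by
$Q_1,Q_2$ is also spanned by $u^2,v^2$ for independent linear forms $u,v$ varying holomorphically.
After a change of $s,t$ this gives $q_0=su^2+tv^2$.
\end{proof}

\subsection{}
Let $\kc$ be the cokernel of $q$. It is a maximal Cohen--Macaulay $\ko_D$-module, of rank one on each
irreducible component $D_i$ of $D$. The adjugate matrix of $q$ induces a symmetric pairing
$$b\colon\kc\otimes\kc\longrightarrow\ko_D(N-1).$$

\begin{lem}\label{lem:regular}
A rational section $m$ of $\kc$ is regular on an open set $W\subset D$ if and only if $b(m,m)$ is regular on the normalization of $W$.
\end{lem}

\begin{proof}
As $\kc$ is Cohen--Macaulay, its sections extend across $\Sigma$. So it suffices to consider the two normal forms.
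In the first, $\kc\simeq\ko/(s)$ and $b(m,m)=m^2$. In the second, $\kc\simeq\ko/(s)\oplus\ko/(t)$, and for $m=(m_1,m_2)$ one has
\begin{equation}\label{eqn:node}
b(m,m)=t\,m_1^2\ \text{ on }\{s=0\},\qquad b(m,m)=s\,m_2^2\ \text{ on }\{t=0\}.
\end{equation}
Since $t$ vanishes to order one, $t\,m_1^2$ has no pole if and only if $m_1$ has none. The same applies to $m_2$.
\end{proof}

\subsection{}\label{sec:cliffinv}
Fix a linear form $\ell$ on $L$ that is general with respect to $D$. Then $D\cup\{\ell=0\}$ has normal crossings outside a
subset of codimension three. Let $K\coloneqq\CC(\PP)$ and consider the non-degenerate quadratic form $\varphi\coloneqq q/\ell$ over $K$.
For a diagonalization $\varphi\simeq\langle a_1,\ldots,a_N\rangle$ put
$$\delta\coloneqq\det\varphi\quad\text{and}\quad\gamma\coloneqq\sum_{i<j}(a_i,a_j)\in\Br(K)[2].$$
Since $-1$ is a square, $\gamma$ is the class of the even Clifford algebra $C_0(\varphi)$ if $N$ is odd. If $N$ is even,
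$\gamma$ is the class of the full Clifford algebra $C(\varphi)$, and $C_0(\varphi)$ is a central simple algebra over
$K(\sqrt\delta)$ whose class is the image of $\gamma$, see \cite[Ch.\ V]{Lam}.

The class $\gamma$ is unramified on
$$A\coloneqq\PP\setminus(D\cup\{\ell=0\}).$$
Over the local ring of $\PP$ at the generic point of $D_i$ we can write $\varphi\simeq\langle s,u_2,\ldots,u_N\rangle$ with a uniformizer $s$ and
units $u_j$. Therefore the residue of $\gamma$ along $D_i$ is
\begin{equation}\label{eqn:residue}
\partial_i\gamma=u_2\cdots u_N=b(m,m)/\ell^{N-1}\ \in\ \CC(D_i)^*/\CC(D_i)^{*2}
\end{equation}
for any non-zero rational section $m$ of $\kc$ on $D_i$.

\begin{remark}\label{rem:odd}
For $j\neq i$, every component of $D_i\cap D_j$ has codimension two in $\PP$. At its general point $q$ has the second normal form, and the two
branches are $D_i$ and $D_j$. By (\ref{eqn:node}) and (\ref{eqn:residue}), $\partial_i\gamma$ has odd order along this component.
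\end{remark}

For a second intersection of quadrics $X'$ we use the same notation with primes.

\begin{prop}\label{prop:residue}
Assume that $V=V'$ and that an isomorphism $L\simeq L'$ has been chosen under which $D=D'$.
If $\partial_i\gamma=\partial_i\gamma'$ for all $i$, then $X$ and $X'$ are projectively isomorphic.
\end{prop}

\begin{proof}
By (\ref{eqn:residue}), the spaces of rational sections of $\kc$ and $\kc'$ are isometric. By Lemma \ref{lem:regular}, an isometry
restricts to an isomorphism $\kc\simeq\kc'$. Now $V^*=H^0(\kc)$, and $q$ is the kernel of the evaluation map
$H^0(\kc)\otimes\ko\to\kc$. Hence $q'=EqF$ for constant invertible matrices $E,F$.

As $q$ and $q'$ are symmetric, $G\coloneqq(F^t)^{-1}E$ satisfies $Gq=qG^t$. Choose a square root $H$ of $G$ that is a polynomial
in $G$. Then $Hq=qH^t$, and so $q'=F^tGqF=(H^tF)^t\,q\,(H^tF)$.
\end{proof}

\section{Kuznetsov's category $\ka_X$ and its graded centre}\label{sec:cat}

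The purpose of this section is to extract from the triangulated category $\ka_X$ the discriminant $D$ and the
Brauer class of $C_0(\varphi)$.

\subsection{}
We recall the following from \cite[Sec.\ 3]{Kuz}. The even and odd parts of the Clifford algebra of $q$ are the locally free sheaves
$$\kb_0=\bigoplus_i{\textstyle\bigwedge}^{2i}V\otimes\ko(-i)\quad\text{and}\quad\kb_1=\bigoplus_i{\textstyle\bigwedge}^{2i+1}V\otimes\ko(-i)$$
on $\PP$. With $\kb_{k+2}\coloneqq\kb_k(1)$, all $\kb_k$ are invertible $\kb_0$-bimodules and $\kb_k\otimes_{\kb_0}\kb_l\simeq\kb_{k+l}$.
Let $Z\to\PP$ be the relative spectrum of the centre of $\kb_0$. If $N$ is odd, then $Z=\PP$. If $N$ is even, then $Z$ is the double cover
$$\pi\colon Y\longrightarrow\PP$$
branched along $D$, which is normal by Lemma \ref{lem:local}. The generic stalk of $\kb_0$ is $C_0(\varphi)$.

\begin{thm}[Kuznetsov, {\cite[Thm.\ 5.5 and Prop.\ 3.13]{Kuz}}]\label{thm:Kuz}
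There is a Fourier--Mukai equivalence between $\ka_X$ and the bounded derived category $\Db(\PP,\kb_0)$ of coherent right $\kb_0$-modules.
If $N$ is even and all quadrics in $\PP$ have corank at most one, then $\kb_0$ is the direct image of an Azumaya algebra on $Y$.
\end{thm}

From now on we identify $\ka_X$ with $\Db(\PP,\kb_0)$. Every object $E$ then has a support $\Supp(E)\subset Z$. Let $S$ be the Serre functor and put
$$T\coloneqq(-)\otimes\ko_\PP(\iota).$$
The following is known, cf.\ \cite{KP}.

\begin{lem}\label{lem:Serre}
One has $S^2\simeq T[2c-2]$.
\end{lem}

\begin{proof}
Since $X$ is smooth, $\Ext^i(E,M)=0$ for $i\gg0$, for every object $E$ and every simple module $M$. So every $E$ is locally of finite projective
dimension over $\kb_0$, and Serre duality on $\PP$ shows that $S$ is given by the bimodule $\kh om_{\ko}(\kb_0,\omega_\PP)[c-1]$.

Let $\tau\colon\kb_N\to\bigwedge^NV\otimes\ko$ be the projection onto the top exterior power. For $v\in V$ and $y$ of the parity of $N-1$,
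one has $\tau(vy)=(-1)^{N-1}\tau(yv)$. Hence $\tau(xy)=\tau(yx)$ for $x$ in $\kb_0$ and $y$ in $\kb_N$. This pairing is perfect,
because it is triangular with the exterior product on the diagonal. Thus $\kh om_\ko(\kb_0,\ko)\simeq\kb_N$ as bimodules, and $S^2$ is given by
$\kb_{2N}(-2c)[2c-2]=\kb_0(\iota)[2c-2]$.
\end{proof}

\subsection{}
Consider the graded rings
$$R\coloneqq\bigoplus_{k\geq0}H^0(Z,\ko(k\iota))\quad\text{and}\quad\kn\coloneqq\bigoplus_{k\geq0}{\rm Nat}({\rm id},T^k),$$
where ${\rm Nat}$ denotes the space of all natural transformations. Multiplication by central sections defines a ring homomorphism $R\to\kn$.
A homogeneous element $\eta\in\kn$ is called \emph{nilpotent on} $E$ if $(\eta^j)_E=0$ for $j\gg0$.

\begin{lem}\label{lem:centre}
For every $\eta\in\kn_k$ there is a unique $r(\eta)\in R_k$ such that $\eta$ acts on all cohomology sheaves of all objects as multiplication by $r(\eta)$.
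The map $r\colon\kn\to R$ is a surjective ring homomorphism, and $\eta$ is nilpotent on $E$ if and only if $r(\eta)$ vanishes on $\Supp(E)$.
\end{lem}

\begin{proof}
Fix $i\in\ZZ$. On $\kb_0(j)[i]$ the transformation $\eta$ is left multiplication by a section of $\kb_0(k\iota)$.
Naturality with respect to sections of $\ko(1)$ shows that this section $r_i$ does not depend on $j$. Naturality with respect to sections of
$\kb_0(j)$, $j\gg0$, shows that it is central, i.e.\ $r_i\in R_k$. Every coherent module $M$ is a quotient of a sum of modules $\kb_0(j)$.
So $\eta$ is multiplication by $r_i$ on $M[i]$.

Let $M$ be the simple module at a general point $z\in Z$. Then $\Ext^1(M,M)\simeq T_zZ\neq0$, since $c\geq2$.
Naturality with respect to a non-zero map $M[i]\to M[i+1]$ gives $r_i(z)=r_{i+1}(z)$. Hence $r(\eta)\coloneqq r_i$ is independent of $i$.
Naturality with respect to the truncation maps $E\leftarrow\tau_{\leq i}E\to\kh^i(E)[-i]$ now proves the first assertion.
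It follows that $r$ is a ring homomorphism, left inverse to $R\to\kn$.

If $\eta$ is nilpotent on $E$, then a power of $r(\eta)$ kills the cohomology of $E$, so $r(\eta)$ vanishes on $\Supp(E)$.
Conversely, if $r(\eta)$ vanishes on $\Supp(E)$, then a power of $\eta$ acts trivially on the cohomology of $E$ and of all its twists.
To conclude, recall that for complexes with cohomology in $w$ fixed consecutive degrees, a composition of $w$ maps that are all
trivial on cohomology is zero.
\end{proof}

\subsection{}
We can now say what an equivalence preserves.

\begin{prop}\label{prop:recover}
Let $\Phi\colon\ka_X\to\ka_{X'}$ be an exact equivalence. Then $c=c'$, $N=N'$, and there is an isomorphism $L\simeq L'$ under which $D=D'$ and
the following holds:

{\rm (i)} If $N$ is odd, then $\gamma=\gamma'$.

{\rm (ii)} If $N$ is even, then $\gamma'-\gamma=(\delta,g)$ for some $g\in K^*$.
\end{prop}

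\begin{proof}
A simple module $M$ satisfies $S^2M\simeq M[2c-2]$. As equivalences commute with Serre functors,
$T'\Phi(M)[2c'-2]\simeq\Phi(M)[2c-2]$. Comparing cohomological degrees gives $c=c'$. Hence $\Phi\circ T\simeq T'\circ\Phi$, and $\Phi$
induces an isomorphism of graded rings $\kn\simeq\kn'$.

By Lemma \ref{lem:centre}, a homogeneous element lies in the kernel of $r$ if and only if it is nilpotent on every object. So we obtain
$R\simeq R'$ and, on taking ${\rm Proj}$, an isomorphism $Z\simeq Z'$. Again by the lemma, it maps $\Supp(E)$ onto $\Supp(\Phi(E))$ for all $E$.

If $N$ is even, then $\omega_Y\simeq\pi^*\ko(N/2-c)$ with $N/2-c>0$. Since $\pi_*\ko_Y\simeq\ko\oplus\ko(-N/2)$, all sections of $\omega_Y$ come from $\PP$.
So the canonical map of $Y$ is $\pi$ followed by a Veronese embedding. In particular, $Y$ is not a projective space, which shows $N\equiv N'\bmod 2$.
Moreover, in the even case $Y\simeq Y'$ descends to an isomorphism $\PP\simeq\PP'$ taking $D$ to $D'$.

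If $N$ is odd, consider the subcategory of objects supported at a point $p\in\PP$. Its Grothendieck group is freely generated by the simple modules
over the even Clifford algebra of $p$. There is one such module if $p\notin D$. There are two if $p$ has corank one, for then the quotient
by the radical is the even Clifford algebra of a non-degenerate form of even rank. Since $\Phi$ respects supports, $\PP\simeq\PP'$ again takes $D$ to $D'$.
In both cases $N=\deg D=N'$.

Finally, $\Phi$ induces an equivalence between the Verdier quotients by the subcategories of objects with support different from $Z$.
By \cite[Thm.\ 3.2]{Miy}, these quotients are the bounded derived categories of the simple algebras $C_0(\varphi)$ and $C_0(\varphi')$.
A morphism in either of them is determined by its action on cohomology, so $\eta\in\kn$ acts there as $r(\eta)$. Every element of $\CC(Z)$ is
a quotient of two elements of some $R_k$. Therefore the induced equivalence is linear over $\CC(Z)\simeq\CC(Z')$. It sends the simple module
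to a shift of the simple module, and so identifies the division algebras underlying $C_0(\varphi)$ and $C_0(\varphi')$.
This proves (i). If $N$ is even, it proves that $\gamma'-\gamma$ is split by $K(\sqrt\delta)$, which is equivalent to (ii).
\end{proof}

\section{Divisors on the discriminant double cover}\label{sec:div}

In this section we control the ambiguity $(\delta,g)$ by a Picard group and prove Theorem \ref{thm:main1}.
Until Section \ref{sec:proof1}, we assume that $N$ is even and $c\geq3$. Let $U\coloneqq\pi^{-1}(A)$. This is a connected \'etale double cover of $A$.
Note that $\Pic(A)=0$.

\subsection{}
The first step uses only the singularities of $D$ in codimension one.

\begin{lem}\label{lem:free}
The group $\Pic(U)$ is free of finite rank, and $c_1\colon\Pic(U)\to H^2(U,\QQ)$ is injective.
\end{lem}

\begin{proof}
A general plane in $\PP$ meets $D\cup\{\ell=0\}$ in a nodal curve. By Zariski's theorem \cite{HL}, the complement of this curve has the same fundamental
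group as $A$. By the theorem of Fulton and Deligne \cite{Ful,Del}, this group is abelian.

A torsion line bundle on $U$ is associated with a character of finite order of $\pi_1(U)$. The character extends to one of finite order of the abelian group
$\pi_1(A)$. So the line bundle is pulled back from $A$ and hence trivial. Thus $\Pic(U)$ is torsion free.

Let $\bar U$ be a smooth projective compactification of $U$. The kernel of the surjection $\Pic(\bar U)\to\Pic(U)$ is generated by the boundary divisors, and
it contains the torsion of $\Pic^0(\bar U)$. As the kernel is finitely generated, $\Pic^0(\bar U)=0$. Therefore $\Pic(\bar U)$ is finitely generated and
$\Pic(\bar U)\otimes\QQ$ injects into $H^2(\bar U,\QQ)$. The kernel of $H^2(\bar U,\QQ)\to H^2(U,\QQ)$ is also spanned by the boundary divisors,
and both assertions follow.
\end{proof}

The next result is the only place where four quadrics behave differently from three.

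\begin{prop}\label{prop:Pic}
If $c\geq4$, then $\Pic(U)=0$.
\end{prop}

\begin{proof}
The universal quadric $\kq\subset\PP\times\PP(V)$ is an ample divisor, smooth by (\ref{eqn:smooth}), and of dimension $N+c-3>N$.
By the Lefschetz hyperplane theorem, $H^N(\kq,\QQ)$ comes from $\PP\times\PP(V)$. The hyperplane class of $\PP$ vanishes on $A$. So the image of
$H^N(\kq,\QQ)\to H^N(\kq_A,\QQ)$ is spanned by $h^{N/2}$, where $h$ is the hyperplane class of $\PP(V)$.

The points of $U$ correspond to smooth quadrics together with one of their two families of maximal linear subspaces. Let
$f\colon\kq_U\to U$ be the base change of $\kq_A\to A$. We write $\pi\colon\kq_U\to\kq_A$ also for the induced double cover, and $\sigma$ for both covering involutions.
Over a finite extension of $\CC(U)$, say of degree $e$, the generic fibre of $f$ contains a maximal linear subspace of the distinguished family.
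Pushing it forward and taking the closure gives an algebraic class $\Gamma\in H^{N-2}(\kq_U,\QQ)$. On every fibre, $\Gamma$ restricts to $e\,l_+$ and $\sigma^*\Gamma$ to $e\,l_-$,
where $l_\pm$ are the classes of the two families. Define
$$\psi\colon H^2(U,\QQ)\longrightarrow H^N(\kq_A,\QQ),\qquad\psi(y)\coloneqq\pi_*(f^*y\cdot\Gamma).$$
From $\pi^*\pi_*={\rm id}+\sigma^*$ and the projection formula one finds
$$f_*(\pi^*\psi(y)\cdot\Gamma)=e^2\,\bigl((l_+.l_+)\,y+(l_+.l_-)\,\sigma^*y\bigr).$$
One of the two intersection numbers is $1$ and the other is $0$. Hence $\psi$ is injective.

Now let $y$ be the class of a divisor. Then $\psi(y)$ is algebraic, so it extends to $\kq$, and thus $\psi(y)=\lambda h^{N/2}$ for some $\lambda\in\QQ$.
The restriction of $\psi(y)$ to a fibre of $\kq_A\to A$ is zero, since $y$ vanishes on points. The restriction of $h^{N/2}$ is non-zero, since $N/2\leq N-2$.
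So $\lambda=0$ and $y=0$. Conclude by Lemma \ref{lem:free}.
\end{proof}

\subsection{}
For smooth plane curves, the following argument is close to \cite[Thm.\ 1.1]{IOOV}.

\begin{prop}\label{prop:count}
The number of projective isomorphism classes of smooth Fano intersections $X'$ of at least two quadrics with $\ka_{X'}\simeq\ka_X$ is at most $|\Pic(U)/2\Pic(U)|$.
\end{prop}

\begin{proof}
For each such $X'$ choose identifications as in Proposition \ref{prop:recover} and write $\gamma'-\gamma=(\delta,g')$. This class is unramified on $A$.
So, if $g'$ has odd order along a prime divisor of $A$, then $\delta$ is a square in the function field of that divisor, i.e.\ the divisor splits in $U$.
Consequently, on $A$ one has
$$\divisor(g')=\pi_*W'$$
for some divisor $W'$ on $U$. It suffices to show that $X'$ and $X''$ are projectively isomorphic if $W'$ and $W''$ have the same class in $\Pic(U)/2\Pic(U)$.

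Write $W'-W''=2W+\divisor(u)$ and $\pi_*W=\divisor(v)$. Then $g'/g''$ is the product of $v^2$, the norm of $u$, and a unit on $A$.
The first two factors do not contribute to the symbol. Up to constants, the units on $A$ are monomials in the functions
$\delta_i\coloneqq\Delta_i/\ell^{\deg\Delta_i}$, where $\Delta_i$ is the equation of $D_i$. Also, $\delta=\prod\delta_i$ up to a constant, and $(a,a)=(a,-1)=0$ for all $a\in K^*$.
Hence, for some set $I$ of components,
$$\gamma'-\gamma''=\Bigl(\delta,\prod_{j\in I}\delta_j\Bigr)=\Bigl(\prod_{i\notin I}\delta_i,\prod_{j\in I}\delta_j\Bigr).$$
Suppose that there exist $i\notin I$ and $j\in I$. As $c\geq3$, the intersection $D_i\cap D_j$ is not empty. The residue of the right hand side along $D_i$ is
the restriction of $\prod_{k\in I}\delta_k$, which by Lemma \ref{lem:local} has order one along each component of $D_i\cap D_j$.
The residue of the left hand side has even order there, by Remark \ref{rem:odd} applied to both $X'$ and $X''$. This is a contradiction.

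So $I$ or its complement is empty. Then $\gamma'=\gamma''$, and Proposition \ref{prop:residue} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}\label{sec:proof1}
By Proposition \ref{prop:recover} we have $N=N'$ and $c=c'$, and we may assume $D=D'$. If $c=2$, all residues lie in $\CC^*/\CC^{*2}=1$.
If $N$ is odd, then $\gamma=\gamma'$. In both cases Proposition \ref{prop:residue} gives the result.
If $N$ is even and $c\geq4$, combine Propositions \ref{prop:Pic} and \ref{prop:count}.
The remaining case is $c=3$ with $N$ even, i.e.\ with $\dim X=N-4$ even.\qed

\section{Deformation theory}\label{sec:def}

We now let $c=3$ and $N=2m\geq8$. The plan is to take two nets with the same discriminant and to deform the discriminant until their Brauer classes become equal.

\subsection{}\label{sec:theta}
Let $P$ be the space of ternary forms of degree $N$ that define smooth curves. Let $B\subset(S^2V^*)^3$ be the set of symmetric matrices $q$ of linear forms on $\PP^2$
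with $\det q\in P$. It is open, and it is non-empty by Bertini's theorem, because the hypersurface of degenerate forms is singular only in
corank at least two, which has codimension three in $S^2V^*$.

For $q\in B$ all quadrics of the net have corank at most one. If $p$ has kernel $\CC v$, then the differential of $\det q$ at $p$ is proportional to $p'\mapsto p'(v)$.
As this is non-zero, (\ref{eqn:smooth}) holds. So $q$ defines a smooth complete intersection $X_q$, and Theorem \ref{thm:Kuz} gives a Fourier--Mukai equivalence
\begin{equation}\label{eqn:twisted}
\ka_{X_q}\simeq\Db(Y,\alpha_q).
\end{equation}
Here $Y$ is a smooth, simply connected surface and $\alpha_q\in\Br(Y)$ is the class of an Azumaya algebra of degree $e\coloneqq2^{m-1}$.

We use two results, both found in papers of Beauville.
\begin{itemize}
\item For $q\in B$ the sheaf $\kc(-1)$ is a theta characteristic without sections. Conversely, every theta characteristic without sections on a smooth
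plane curve of degree $N$ arises in this way \cite[Prop.\ 4.2]{BeaDet}.
\item For even $N$, the monodromy group of the family of smooth plane curves of degree $N$ is the full integral symplectic group \cite[Thm.\ 4]{BeaMon}.
\end{itemize}
By the second, the finite \'etale cover of $P$ parametrizing even theta characteristics is irreducible. By the first, those without sections form a non-empty open subset of it.
Therefore, over a dense open subset of $P$, every even theta characteristic comes from a net. In particular, $\det\colon B\to P$ is dominant, and its
general fibre contains nets with non-isomorphic cokernel sheaves.

\subsection{}
For $F\in P$ let $Y_F$ be the double plane $w^2=F$ and let $J(F)\coloneqq\CC[x,y,z]/(\partial F)$ be the Jacobian ring. The residue description of the
cohomology of weighted hypersurfaces \cite{Ste,Tu} gives
$$H^{1,1}(Y_F)_{\rm pr}\simeq J(F)_{3m-3}\quad\text{and}\quad H^{0,2}(Y_F)\simeq J(F)_{5m-3}.$$
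For $\lambda\in H^{1,1}(Y_F)_{\rm pr}$, the infinitesimal variation of Hodge structure
$$\overline\nabla\lambda\colon T_FP=\CC[x,y,z]_{2m}\longrightarrow H^{0,2}(Y_F)$$
is multiplication by $\lambda$, up to a non-zero constant.

\begin{lem}\label{lem:Jac}
For $F$ in a dense Zariski open subset of $P$, there is a class $\lambda\in H^{1,1}(Y_F)$ for which $\overline\nabla\lambda$ is surjective.
\end{lem}

\begin{proof}
Take $\lambda=(xyz)^{m-1}$. Surjectivity is an open condition on $F$, so it is enough to check it for $F=x^{2m}+y^{2m}+z^{2m}$.
There, $J(F)_{5m-3}$ is spanned by monomials with all exponents at most $2m-2$. Each exponent of such a monomial is at least $5m-3-2(2m-2)=m+1$.
Hence the monomial is divisible by $\lambda$.
\end{proof}

\begin{lem}\label{lem:Green}
Let $F$ be as in Lemma \ref{lem:Jac}, let $\Delta\subset P$ be an open ball around $F$, and let $\xi\in H^2(Y_F,\ZZ/e\ZZ)$.
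Then for some $t\in\Delta$ the parallel transport of $\xi$ to $Y_t$ is the class of a line bundle.
\end{lem}

\begin{proof}
This is Green's argument, see \cite[Prop.\ 5.20]{Voi} and its proof. Real classes are Zariski dense in $H^{1,1}(Y_F)$, so we may take $\lambda$ real.
Trivialize the cohomology over $\Delta$ and consider the projection
$$\{(t,v)\in\Delta\times H^2(Y_F,\RR)\mid v\in H^{1,1}(Y_t)\}\longrightarrow H^2(Y_F,\RR).$$
Its source is defined by the vanishing of the $(0,2)$-part of $v$. At $(F,\lambda)$, the derivative of this equation with respect to $t$ is $\pm\overline\nabla\lambda$,
which is surjective. By the implicit function theorem, the image of the projection contains a neighbourhood of $\lambda$. The image is stable under scaling, so it contains a non-empty open cone.

Since $Y_F$ is simply connected, $\xi$ lifts to an integral class. Its lifts form a translate of a full lattice, which meets every non-empty open cone.
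Now apply the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}
(i) Let $P^\circ\subset P$ be a dense Zariski open subset over which the following hold: the map $\det\colon B\to P$ is smooth;
each fibre contains two nets with non-isomorphic cokernel sheaves; the curves have no non-trivial automorphisms; and Lemma \ref{lem:Jac} applies.
Its preimage $B^\circ$ is a dense Zariski open subset of $(S^2V^*)^3$. It suffices to approximate any $q\in B^\circ$ by nets that have a non-isomorphic partner.

Put $F\coloneqq\det q$ and choose $q'$ in the same fibre with $\kc'\not\simeq\kc$. Over an arbitrarily small ball $\Delta\subset P^\circ$ around $F$ there are
holomorphic sections $t\mapsto q_t$ and $t\mapsto q'_t$ of $\det$ through $q$ and $q'$.
The sheaves $\kc_t$ and $\kc'_t$ are line bundles of the same degree. By semicontinuity, after shrinking $\Delta$, they are non-isomorphic for all $t\in\Delta$.

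It follows that $X_{q_t}\not\simeq X_{q'_t}$ for all $t\in\Delta$. Indeed, both Picard groups are generated by $\ko(1)$, so an isomorphism would be linear
and would identify the two nets. The induced automorphism of $\PP^2$ preserves the discriminant curve and is therefore the identity. This would give $\kc_t\simeq\kc'_t$.

The even Clifford algebras of $q_t$ and $q'_t$ form two families of Azumaya algebras of degree $e$ on the same family of surfaces $Y_t$.
Their images under the boundary map
$$H^1(Y_t,{\rm PGL}_e)\longrightarrow H^2(Y_t,\mu_e)\simeq H^2(Y_t,\ZZ/e\ZZ)$$
are topological invariants and hence are parallel in $t$. Let $\xi_t$ be their difference. In the Kummer sequence
$$\Pic(Y_t)\longrightarrow H^2(Y_t,\mu_e)\longrightarrow\Br(Y_t)$$
it maps to $\alpha_{q_t}-\alpha_{q'_t}$. By Lemma \ref{lem:Green}, there is a point $t\in\Delta$ at which $\xi_t$ comes from $\Pic(Y_t)$.
There $\alpha_{q_t}=\alpha_{q'_t}$, and (\ref{eqn:twisted}) yields Fourier--Mukai equivalences
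$$\ka_{X_{q_t}}\simeq\Db(Y_t,\alpha_{q_t})\simeq\Db(Y_t,\alpha_{q'_t})\simeq\ka_{X_{q'_t}}.$$

\smallskip

(ii) If $D$ is smooth, the complement of $U$ in $Y$ consists of two irreducible curves, of classes $\pi^*\ko(1)$ and $\pi^*\ko(m)$.
So the free group $\Pic(U)$ has rank $\rho(Y)-1$, and the bound is Proposition \ref{prop:count}.
For very general $F$ one has $\rho(Y_F)=1$ by the Noether--Lefschetz theorem for double planes \cite{Bui}. Since $\det$ is dominant, this applies to the very general $X$.

\smallskip

(iii) Here $D$ may be singular. Make the identifications of Proposition \ref{prop:recover}. We claim that the universal quadrics $\kq$ and $\kq'$
have isomorphic fibres over every scheme point of $\PP^2$.

At a closed point, both coranks equal the multiplicity of $D$, by Lemma \ref{lem:local}.
At the generic point of a curve, the two forms again have the same rank, and if this rank is even, then it is $N$ and they have the same discriminant.
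The residue field is $C_1$, so forms in three variables are isotropic, and these data determine the form up to a scalar.
At the generic point, write $\gamma'-\gamma=(\delta,g)$. As $N$ is even, $\varphi'$ and $g\varphi$ have the same dimension, discriminant, and Clifford invariant.
The field $K$ is $C_2$, so the third power of the fundamental ideal of its Witt ring vanishes, and $\varphi'\simeq g\varphi$ by \cite{EL}. This proves the claim.

Spreading out these isomorphisms and using Noetherian induction, we get $[\kq]=[\kq']$. The projection $\kq\to\PP(V)$ is a projective bundle with fibre $\PP^2$ over $X$
and with fibre $\PP^1$ over its complement. Hence $[\kq]=[\PP(V)]\cdot[\PP^1]+\LL^2\cdot[X]$, and similarly for $X'$.\qed

\section{Further comments}

The proofs describe all partners of an even-dimensional intersection $X_q$ of three quadrics with smooth discriminant.
By Proposition \ref{prop:recover}, the injectivity of $\Br(Y)\to\Br(\CC(Y))$, and (\ref{eqn:twisted}), they are exactly the varieties $X_{q'}$ with $\det q'=\det q$ and $\alpha_{q'}=\alpha_q$.
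So their number is also bounded by the number of even theta characteristics, which depends only on the dimension. For cubic fourfolds there is no uniform bound \cite{Per}.

What $\ka_X$ forgets is the odd part of the Clifford algebra. As in \cite{HR}, a single auto-equivalence restores the missing information.
Here it is $O\coloneqq(-)\otimes_{\kb_0}\kb_1$, which satisfies $O^2\simeq(-)\otimes\ko_\PP(1)$.

\begin{prop}
Let $X$ and $X'$ be smooth Fano intersections of three quadrics of even dimension, and let $\Phi\colon\ka_X\to\ka_{X'}$ be an exact equivalence with
$\Phi\circ O\simeq O'\circ\Phi$. Then $X\simeq X'$.
\end{prop}

\begin{proof}
Repeat Section \ref{sec:cat} with $O^2$ in place of $T$. The degree one part of the resulting ring $R$ is $L^*$, and we use $R\simeq R'$ to identify $L$ with $L'$.
On the Verdier quotient considered in the proof of Proposition \ref{prop:recover}, the linear form $\ell$ defines an isomorphism ${\rm id}\simeq O^2$, and $\Phi$ respects it.
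For a simple $C_0(\varphi)$-module $M$, this isomorphism makes $\Hom(M,M)\oplus\Hom(M,OM)$ a $K$-algebra, which is preserved by $\Phi$.
By adjunction, it is the endomorphism algebra of the $C(\varphi)$-module $M\otimes_{C_0(\varphi)}C(\varphi)$, so its Brauer class is $\gamma$.
Hence $\gamma=\gamma'$, and Proposition \ref{prop:residue} applies.
\end{proof}

\end{document}
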